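# A Jakobson–Rees theorem for meromorphic functions, with a phase transition at order two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In any natural family, a Misiurewicz meromorphic function of order less than two is a Lebesgue density point of maps that satisfy the Collet–Eckmann condition and preserve an ergodic probability measure equivalent to area. In particular, such maps have positive measure in the family $\lambda\tan z$, and the bifurcation locus of that family has positive area. The threshold is sharp. For generalized Nevanlinna functions the conclusion fails at order two, and above order two Misiurewicz maps are density points of *hyperbolic* maps.

## 1. Introduction

Chen and Keen [CK], following [KK, FK], described how hyperbolic components are arranged in the parameter spaces of the tangent family and of generalized Nevanlinna functions. Astorg, Benini and Fagella [ABF] extended their theorem on virtual centers to all natural families of finite type, and proved that $J$-stability is dense. We address the metric question: do the hyperbolic components fill almost all of parameter space, or does chaos occur with positive probability?

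### Definitions

All our maps $f:\mathbb C\to\widehat{\mathbb C}$ are transcendental meromorphic, with a finite set $S$ of singular (critical or asymptotic) values. We write $|Df|$ for the spherical derivative.

A *natural family* is a family $f_\lambda=\phi_\lambda\circ f_0\circ\psi_\lambda^{-1}$ of such maps. Here $\phi_\lambda,\psi_\lambda$ are holomorphic motions of the sphere over a ball in $\mathbb C^k$, based at $0$, and $\psi_\lambda(\infty)=\infty$.

The map $f$ is *hyperbolic* if all its singular values are attracted to attracting cycles. It is *Misiurewicz* if $S\subset\mathbb C$, every singular value lands on a repelling cycle, and $f^n(S)\cap S=\emptyset$ for $n\ge1$. It is *stochastic* if:

1. its Julia set is $\widehat{\mathbb C}$;
2. for some $c>0$, every $v\in S$ has its whole orbit in $\mathbb C$ and satisfies the Collet–Eckmann condition $|Df^n(v)|\ge ce^{cn}$;
3. it preserves an ergodic probability measure equivalent to area, with finite positive Lyapunov exponent.

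A *Nevanlinna function* has no critical points and a finite number $m\geq2$ of logarithmic tracts. These functions form the class $\mathcal N_m$ and have order $m/2$. A *generalized Nevanlinna function* is $Q_1\circ G\circ Q_2$, with $G\in\mathcal N_m$, $Q_1$ rational and $Q_2$ a polynomial, both nonconstant. (In [CK], $Q_1$ is a polynomial.)

### Previous results

Stochastic maps have positive measure in the real quadratic family [J, BC] and among rational maps [R, As]. An asymptotic value behaves like the image of an infinitely flat critical point, and much less is known in that case.

- For interval maps with a critical point of type $\exp(-|x|^{-a})$, Thunberg [Th] obtained positive measure when $a<1/8$. The natural integrability threshold there is $a<1$.
- In the exponential family, Dobbs [D2] proved the opposite behavior: Misiurewicz maps are density points of hyperbolic maps.
- Aspenberg and Cui [AC] proved the same for entire Misiurewicz maps of finite type, in a wider sense, whose Julia sets have zero area. They suggested that other entire families might instead behave like rational maps.
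- Finite invariant densities for individual Misiurewicz meromorphic maps are well understood [KS, MU, D1], and the order two appears there. But Misiurewicz parameters have measure zero in the full parameter spaces [AC].

To my knowledge, no nontrivial transcendental family was known to contain a positive measure set of stochastic maps.

### New results

**Theorem A.** *Let $(f_\lambda)$ be a natural family with $f_0$ Misiurewicz. Suppose that $f_0$ has order less than $2$, or more generally that*
$$\log^+|Df_0|+\log\frac1{\operatorname{dist}(f_0(\cdot),S_0)}\in L^q(\widehat{\mathbb C})\quad\text{for some }q>1.\tag{I}$$
*Then $0$ is a Lebesgue density point of a Borel set of stochastic parameters.*

There is no transversality assumption, and no restriction on the number of tracts or on the critical multiplicities. Condition (I) also holds for elliptic functions, by periodicity.

**Theorem B.** *Let $(f_\lambda)$ be a natural family in which no singular value is persistently preperiodic. Let $f_0$ be a Misiurewicz generalized Nevanlinna function of order $\rho$.*

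*(a) If $\rho>2$, then $0$ is a Lebesgue density point of hyperbolic parameters.*

*(b) If $\rho=2$, the parameters for which an asymptotic value is attracted to an attracting cycle have positive lower density at $0$.*

I do not prove density one in (b). Neither theorem covers entire functions, for which $\infty\in S$.

**Corollary C.** *Every open set meeting the bifurcation locus of $\lambda\tan z$ contains a positive area set of stochastic parameters lying in that locus. Stochastic maps also have positive measure in $\mathcal N_2$ and in $\mathcal N_3$.*

The transition can be seen in explicit families. Let $G_m=y_1/y_2$, where $y_1,y_2$ solve $y''+z^{m-2}y=0$ with initial data $(0,1)$ and $(1,0)$ at the origin. Thus $G_2=\tan$.

**Corollary D.** *Each family $\lambda G_m$ has infinitely many Misiurewicz parameters. At each of them, stochastic parameters have density one if $m\le3$. Hyperbolic parameters have positive lower density if $m=4$, and density one if $m\ge5$.*

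### Method

A passage through a tract loses almost all the expansion that is later recovered along the singular orbit. Return times therefore have only polynomial tails. We replace the usual exponential estimates by a self-improving $L^p$ inequality for the cost of reaching a large scale, measured with a maximal function.

We borrow regular branches from Yoccoz [Y], distortion sums from Tsujii [Ts], nice sets from Rivera-Letelier [RL], and the phase–parameter viewpoint from Avila and Moreira [AM]. Theorem B follows the general strategy of [D2].

## 2. Preliminaries

### 2.1 Conventions

Distances are chordal, normalized so that the sphere has diameter $1$. The area $|E|$ is spherical, with total mass $1$. For a ball $B$, the ball $\theta B$ has the same center and $\theta$ times the radius. Constants $C,c$, and those implicit in $\asymp$, are uniform for $\lambda$ near $0$. We often drop $\lambda$ and write $z_i=f^i(z)$. The singular values of $f_\lambda$ are $v(\lambda)=\phi_\lambda(v)$, $v\in S_0$.

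By the $\lambda$-lemma, $\phi_\lambda^{\pm1}$ and $\psi_\lambda^{\pm1}$ are uniformly quasisymmetric, with dilatations and Hölder exponents tending to $1$ as $\lambda\to0$. Also, $\phi_\lambda(z)$ and $\psi_\lambda(z)$ are Lipschitz in $\lambda$, uniformly in $z$.

A *branch of order $n\ge1$*, on a ball $B$ of radius at most $1/4$, is a holomorphic map $g:B\to\mathbb C$ such that
$$f^n\circ g=\mathrm{id},\qquad f^i(g(B))\cap S=\emptyset\quad(1\le i\le n).$$
A branch omits $\infty$ and some point of a fixed compact subset of $\mathbb C$. For $n\ge2$, take a pole. For $n=1$, take a preimage of one of two fixed regular values at distance more than $1/2$. Hence Koebe's theorems hold for branches in the spherical metric, with uniform constants.

Put
$$d(y)=\min\{\tfrac14,\operatorname{dist}(y,S)\},\qquad r(y)=\log\frac1{d(y)},\qquad \sigma(z)=\frac{d(fz)}{|Df(z)|},$$
with $\sigma=0$ on $f^{-1}(S)\cup\{\infty\}$. By Koebe there is $c_0>0$ such that $f$ maps $B(z,c_0\sigma(z))$ injectively into $B(fz,d(fz)/4)$. On the first ball, $\sigma\asymp\sigma(z)$ and $\log|Df|$ is $C/\sigma(z)$-Lipschitz. Consequently
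$$\sigma(z)\le C\big(\sigma(x)+\operatorname{dist}(z,x)\big)\ \text{ for all }x,z,\qquad\text{and so }\sigma\le C.\tag{2.1}$$

Put $t_i(x)=|Df^i(x)|/d(x_i)$, so that $t_{i+1}(x)=|Df^i(x)|/\sigma(x_i)$.

**Lemma 1.** *There is $\kappa\in(0,1)$ with the following property. If $s\sum_{i=1}^kt_i(x)\le\kappa$, then $f^k$ is injective on $B(x,4s)$. For $z$ in this ball, $|Df^i(z)|\asymp|Df^i(x)|$ for $i\le k$, and $z_i\in B(x_i,c_0\sigma(x_i))$ for $i<k$.*

*Proof.* Suppose the derivatives agree within a factor $2$ up to time $i<k$. Then $\operatorname{dist}(z_j,x_j)\le Cs\,t_{j+1}(x)\sigma(x_j)$ for $j\le i$. The logarithmic distortion at time $i+1$ is therefore at most $C\kappa\le\log2$. Induct on $i$. ∎

### 2.2 A weight

Order less than $2$ implies (I). Indeed, let $h$ be meromorphic of order less than $\rho'<2$. For $|z|\le t$, the Poisson–Jensen formula gives
$$\log^+|h(z)|\le3m(2t,h)+\sum_{\text{poles }|b|<2t}\log\frac{4t}{|z-b|}.$$
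By Minkowski's inequality, the spherical integral of $(\log^+|h|)^q$ over $t/2<|z|<t$ is $O(t^{q\rho'-2})$. Choose $1<q<2/\rho'$, sum over dyadic $t$, and apply this to $f_0'$ and to $1/(f_0-v)$ for $v\in S_0$.

We assume (I) through Section 5. It is not used in §2.1, §2.3 or §4.1.

**Lemma 2.** *There are $p\in(1,2]$ and functions $w=w_\lambda:\widehat{\mathbb C}\to[1,\infty]$, jointly Borel in $(\lambda,z)$, with these properties.*

*(W1) $w(z)\ge r(fz)+\big|\log|Df(z)|\big|$, and $w=\infty$ exactly where $\sigma=0$. Near a point where $\sigma_0>0$, the $w_\lambda$ are uniformly bounded for small $\lambda$.*

*(W2) $\int_Bw^p\le C|B|\,w(x)^p$ for every ball $B\ni x$. The functions $w_\lambda^p$ are uniformly integrable.*

*(W3) Let $y=f_\lambda(z)$ and $d=d_\lambda(y)>0$. The local inverse at $z$ continues holomorphically to inverses $g_{\lambda'}(y')$ of $f_{\lambda'}$, for $|\lambda'-\lambda|<cd$ and $y'\in B(y,d/4)$. It is $C/d$-Lipschitz in $(\lambda',y')$, and $w_{\lambda'}(g_{\lambda'}(y'))\asymp w_\lambda(z)$.*

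*Proof.* Let $u_\lambda=r\circ f_\lambda+\log^+(1/\sigma_\lambda)$. By (I), $u_0\in L^q$. With $\mathcal M$ the uncentered Hardy–Littlewood maximal operator, put
$$w_0=C\,(\mathcal Mu_0^q)^{1/q},\qquad w_\lambda=w_0\circ\psi_\lambda^{-1}.$$

(W1) Hölder continuity gives $d_\lambda(\phi_\lambda y)\ge c\,d_0(y)^2$. By quasisymmetry of $\phi_\lambda$, the map $\psi_\lambda$ sends $B(z,c\sigma_0(z))$ into a component of $f_\lambda^{-1}B(y,d_\lambda(y)/2)$, where $y=f_\lambda(\psi_\lambda z)$. Koebe and Hölder continuity then give $\sigma_\lambda(\psi_\lambda z)\ge c\,\sigma_0(z)^2$. Thus $u_\lambda\circ\psi_\lambda\le Cu_0$, which gives the inequality. The other assertions hold because $u_0$ is locally bounded where $\sigma_0>0$ and tends to infinity at the other points.

(W2) We use the argument of Coifman and Rochberg [CR]. On $B$ we have $\mathcal M(u_0^q1_{(3B)^c})\le Cw_0(x)^q$. Applying the weak $(1,1)$ inequality to $u_0^q1_{3B}$ gives
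$$|B\cap\{w_0>t\}|\le C(w_0(x)/t)^q|B|.$$
Astala's area distortion theorem [AIM, §13.1] states that
$$\frac{|\psi_\lambda E|}{|\psi_\lambda B|}\le C\left(\frac{|E|}{|B|}\right)^{1/K_\lambda}\qquad(E\subset B),$$
where $K_\lambda$ is the dilatation. Together with quasisymmetry, it gives the same weak inequality for $w_\lambda$, with exponent $q/K_\lambda$. Take $1<p<\min(q,2)$ and $\lambda$ small, and integrate in $t$. Taking $B=\widehat{\mathbb C}$ gives uniform integrability.

(W3) The continuation exists on a domain twice as large, because $S$ moves by $O(|\lambda'-\lambda|)$. It omits three separated, holomorphically moving points: $\infty$ and two preimages of a regular value. Montel's theorem gives the Lipschitz bound.

Next, $w_0(z')\asymp w_0(z)$ if $\operatorname{dist}(z,z')\le c\sigma_0(z)$. Indeed, $u_0\asymp u_0(z)$ on $B(z,c_0\sigma_0(z))$. A ball that contains one of the two points, and is not contained in this ball, has a bounded multiple containing the other point.

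Finally, let $\Omega=\phi_\lambda^{-1}B(y,d/2)$. The points $\psi_{\lambda'}^{-1}g_{\lambda'}(y')$ and $\psi_\lambda^{-1}z$ lie in the same component of $f_0^{-1}\Omega$. By quasisymmetry, $\Omega$ is a union of boundedly many connected open sets that are small compared with their distance to $S_0$. Lift these sets and chain the preceding estimate. ∎

The *cost* of an orbit segment is $W_n(z)=\sum_{i<n}w(z_i)\ge n$. By (W3) and Koebe, $W_n\circ g$ varies by a bounded factor on $\frac12B$, for every branch $g$ of order $n$ on $B$.

Since $w\asymp w(z)$ on $B(z,c_0\sigma(z))$, the integral of $w$ over this ball is comparable to $\sigma(z)^2w(z)$. So (2.1) and (W2) give, where $\sigma(z)>0$,
$$(\sigma\sqrt w)(z)\le C\big(\sigma(x)+\operatorname{dist}(z,x)\big)\sqrt{w(x)},\qquad \sigma\sqrt w\to0\ \text{ uniformly as }\sigma\to0.\tag{2.2}$$

### 2.3 The Misiurewicz map

Let $P=\bigcup_{n\ge0}f_0^n(S_0)$. It is finite and contains no critical point. By the classification of Fatou components for maps of finite type [Be], $J(f_0)=\widehat{\mathbb C}$. Hence prepoles are dense.

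Call $z$ *terminal* if $\sigma_0(f_0^kz)=0$ for some $k\ge0$. There are countably many terminal points.

Every other point $z$ is *conical*, in the following sense. For a fixed $\eta_0>0$ and infinitely many $n$, there is a branch of order $n$ on $B(z_n,\eta_0)$ sending $z_n$ to $z$, and $|Df_0^n(z)|\to\infty$ along these $n$. Indeed, the orbit either lands on a repelling cycle in $P$ without passing through $S_0$ at a positive time, or is infinitely often at a definite distance from $P$. Both cases give the branches. Their images omit all prepoles of order less than $n$, so their derivatives tend to zero by Koebe.

Given a neighborhood of $\infty$, a definite proportion of each ball of radius $\eta_0/2$ eventually enters it. By the Lebesgue density theorem, *almost every $f_0$-orbit enters every neighborhood of $\infty$.*

Each $a\in P$ continues as a preperiodic point $\hat a(\lambda)$. There are local coordinates $\zeta_{a,\lambda}$ centered at these points, holomorphic in $\lambda$, in which $f_\lambda$ is linear. A singular value $v$ is persistently preperiodic exactly when $\zeta_{v,\lambda}(v(\lambda))\equiv0$. Otherwise we call it *active*.

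Suppose the parameter is one-dimensional and $v$ is active. Then $\zeta_{v,\lambda}(v(\lambda))$ vanishes at $0$ to some order $k_v\ge1$. For large $N$ put
$$A_N=\{e^{-N-1}\le|\lambda|\le e^{-N}\}.$$
Choose $n_v=O(N)$ so that $|Df_0^{n_v}(v)|e^{-k_vN}$ is comparable to a small fixed constant. Put $\xi_v(\lambda)=f_\lambda^{n_v}(v(\lambda))$. For $|\lambda|\le2e^{-N}$, the product of the $n_v$ linear factors changes by a factor $1+O(Ne^{-N})$. Hence
$$\xi_v(e^{-N}t)=\zeta_{a,0}^{-1}(c_Nt^{k_v})+o(1)\quad\text{uniformly for }|t|\le2,\tag{2.3}$$
where $a\in P$ and $|c_N|$ is small and bounded below. Until time $n_v$, the orbit stays near $P$ and its derivative grows exponentially.

## 3. Following a singular orbit

Fix $\gamma\in(1/p,1)$ and $\beta=(1-\gamma)/4$. A singular value $v$ satisfies $H(K,L)$ if for every $r\in[1,L]$ there is $n$ with
$$|Df^n(v)|\ge e^r,\qquad W_n(v)\le Kr,\qquad w(v_i)\le Kr^\gamma\quad(i<n).$$
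A parameter satisfies $H(K,L)$ if all its singular values do. Constants may now depend on $K$ unless stated otherwise, but never on $L$.

The next lemma says that a small ball about $v$ can be iterated with bounded distortion until it nearly reaches the local scale $\sigma$.

**Lemma 3.** *Given $K$, there is $r_1$ such that the following holds for all small $\lambda$ satisfying $H(K,L)$. For $v\in S$ and $r\in[r_1,L]$ there is $k\ge0$ with*
$$\sum_{i=1}^kt_i(v)\le\kappa e^r,\qquad t_{k+1}(v)\ge r^{-\beta}e^r,\qquad W_k(v)\le Kr,\qquad w(v_k)\le Kr^\gamma.$$

*Proof.* Let $m$ be least with $\sum_{i=1}^mt_i(v)>\kappa e^r$. It is at most the time $n$ given by $H(K,L)$. Choose $k+1\in[1,m]$ maximizing $t_{k+1}(v)$, and call the maximum $t^*$. It suffices to prove
$$\sum_{i=1}^mt_i(v)\le\kappa r^\beta t^*.\tag{3.1}$$

For $f_0$, the numbers $t_i(v)$ are comparable to an increasing geometric sequence. So there is $C_0$ such that, for any fixed $r_2$, the sum is at most $C_0t^*$ when $r\le r_2$ and $\lambda$ is small enough. We choose $r_1$ large, in particular with $\kappa r_1^\beta\ge C_0$. We then choose $r_2$, and then the neighborhood of $\lambda=0$.

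For $r>r_2$ we use induction on $\lfloor r\rfloor$. Note that $r(v_i)\le Kr^\gamma\le r-1$ for $1\le i\le m$. Put
$$\Phi_i(z)=t_i(z)/\sqrt{r(z_i)},$$
with $\Phi_{i+1}(z)=\infty$ if $\sigma(z_i)=0$. Otherwise
$$\Phi_{i+1}(z)\ge|Df^i(z)|\big/(\sigma\sqrt w)(z_i).\tag{3.2}$$
We show that $\Phi$ doubles in a controlled way along orbits.

*Deep points.* Suppose $r'=r(z)\in[r_1,r-1]$. Apply the induction hypothesis to $r'$ and the singular value $v'$ nearest to $z$, obtaining $k'$. Lemma 1 gives $\sum_{i=0}^{k'}t_i(z)\le Ct_0(z)$. With $s=e^{-r'}|Df^{k'}(v')|$, we have $\sigma(v'_{k'})\le r'^\beta s$ and $\operatorname{dist}(z_{k'},v'_{k'})\le Cs$. By (2.2) and (3.2),
$$\Phi_{k'+1}(z)\ge c\,e^{r'}r'^{-\beta-\gamma/2}=c\,r'^\beta\Phi_0(z)\ge2\Phi_0(z),$$
provided $r_1$ is large.

*Shallow points.* We claim there is $n_1$ such that, for small $\lambda$, every $z$ has some $1\le i\le n_1$ with $\Phi_i(z)\ge2e^{r_1}$. Near a conical point of $f_0$ such a time exists because $\Phi_i\ge|Df^i|$. Near a terminal point, apply (3.2) and (2.2) at the first time when $\sigma_0$ vanishes along its orbit. Compactness proves the claim. If $r(z)<r_1$, this time satisfies $\Phi_i(z)\ge2\Phi_0(z)$.

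Now cut $[1,m]$ into intervals $I_0,\dots,I_l$. Start a new interval whenever $\Phi_i(v)$ first reaches twice its value at the start of the current one. The two cases give
$$\sum_{I_j}t_i(v)\le C_1\max_{I_j}t_i(v),$$
with $C_1$ independent of $r_2$. Since $\Phi_i\le t_i\le\sqrt r\,\Phi_i$, we also have
$$\max_{I_j}t_i(v)\le t^*\min\{1,2^{1+j-l}\sqrt r\}.$$
Summing gives $\sum_{i=1}^mt_i(v)\le CC_1t^*\log r$. This proves (3.1) if $r_2$ is large. ∎

## 4. Reaching a large scale

### 4.1 An induced Markov map

Let $\widehat U=B(\infty,R)$. Call a branch $g$ of order $n$ on $\widehat U$ *regular* if each set $f^ig(\widehat U)$, $0\le i<n$, has diameter at most its distance to $\infty$.

Fix $R$ much smaller than $\operatorname{dist}(\infty,P)$. By Koebe, every inverse branch of an iterate of $f_0$ on $\widehat U$ is then regular with room to spare. Each one persists as a regular branch for small $\lambda$.

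If $g$ is regular of order $n$, so is $f^i\circ g$ for $i<n$. If $g,g'$ are regular and $g'(\widehat U)\subset\widehat U$, then $g\circ g'$ is regular.

Fix $\delta\ll R$. If $g$ is regular and $g(\widehat U)$ meets $B(\infty,2\delta)$, then
$$g(\widehat U)\subset B(\infty,4\delta),\qquad |Dg|\le\tfrac1{10}\ \text{ on }\tfrac12\widehat U.\tag{4.1}$$

Let $B_\delta=B(\infty,\delta)$. Let $U$ be the component containing $\infty$ of $B_\delta\cup\bigcup_{g\text{ regular}}g(B_\delta)$. We claim that $U\subset2B_\delta$.

Let $U_n$ be defined in the same way using orders at most $n$, and suppose $U_{n-1}\subset2B_\delta$. Consider a component $Z$ of the union of the sets $g(B_\delta)$ of order at most $n$, with $Z\cap B_\delta\neq\emptyset$. Let $g$ have the least order $k$ occurring in $Z$. Then $f^kZ\subset U_{n-1}$, so $Z\subset g(2B_\delta)$. By (4.1), $\operatorname{diam}Z<\delta$. Hence $U_n\subset2B_\delta$, proving the claim.

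By construction and closure under composition, each $g(U)$ is contained in $U$ or disjoint from it. Hence any two sets $g(U)$ are nested or disjoint. Call the maximal ones *cells*. On a cell $g(U)$ of order $n$, put $F=f^n$.

Thus $F$ maps each cell onto $U$. The inverse branches of $F^j$ are regular, have bounded distortion on $U$, and map $\widehat U$ to sets of diameter at most $Ce^{-j}$. In particular:

**(M)** *Choose $z$ according to area, and let $j\geq1$. Conditionally on the cells containing $z,\dots,F^{j-1}z$, the probability that $F^jz\in E\subset U$ is comparable to $|E|$.*

The constants here are independent of $K$. For $f_0$, the map $F$ is the first entry map to $U$, and it is defined almost everywhere.

Whenever $F$ is defined almost everywhere, $F|_U$ is an expanding map with full branches and Koebe distortion. It then has an ergodic invariant probability $\nu$ with density bounded above and below [Aa, Ch. 4].

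### 4.2 The main estimate

Define, with $\inf\emptyset=\infty$,
$$T(z,s)=\inf\{W_n(z):\ z\in g(U),\ g\text{ regular of order }n,\ g(\widehat U)\subset B(z,s)\}.$$
This decreases in $s$. The function $\tau=T(\cdot,2)$ is the cost of one step of $F$.

Suppose a branch of order $k$ on $B(z_k,s')$ sends $z_k$ to $z$, and $s|Df^k(z)|\le s'$. By Koebe, composing it with a regular branch whose image lies in $B(z_k,cs')$ gives a regular branch. Thus
$$T(z,s)\le W_k(z)+T\big(z_k,\,cs|Df^k(z)|\big).\tag{4.2}$$

**Proposition 4.** *For each $K$ there are $X_K,\varepsilon_K>0$ such that, if $|\lambda|<\varepsilon_K$ and $\lambda$ satisfies $H(K,L)$, then*
$$\|\min(\tau,L)\|_p\le X_K,\qquad \|\min(\tau,L)\|_1\le M.$$
*The constant $M$ is independent of $K$.*

*Proof.* A tilde denotes truncation at $L$. Let $X=\|\tilde\tau\|_p\ge1$. Using $C+\log(1/s)$ steps of $F$, and (M), we get
$$\|\tilde T(\cdot,s)\|_p\le CX(1+\log(1/s)),\qquad 0<s\le1.\tag{4.3}$$
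For $y\notin S$ and $h\ge0$, put $D_y=B(y,d(y)/4)$ and
$$a(y,h)=\Big(\frac1{|D_y|}\int_{D_y}\tilde T(\cdot,e^{-h}d(y))^p\Big)^{1/p},\qquad Y=1+\sup_{y,h}\frac{a(y,h)}{(1+h)\,r(y)}.$$
Truncation makes $Y$ finite.

**Step 1: cutting a ball.** If $B=B(x,s)$ and $s\ge\sigma(x)$, then
$$\int_B\tilde T(\cdot,e^{-h}s)^p\le CY^p(1+h)^p\int_{CB}w^p.\tag{4.4}$$
To see this, cover $\widehat{\mathbb C}\setminus S$ by balls $D_y$ with bounded overlap. The components of their preimages have bounded overlap and cover all but countably many points.

Let $D'$ be such a component meeting $B$. By (2.1), $\sigma\asymp\operatorname{diam}D'\le Cs$ on $D'$. So $D'\subset CB$, and (4.2) gives
$$\tilde T(z,e^{-h}s)\le w(z)+\tilde T(fz,e^{-h-C}d(y))\qquad(z\in D').$$
On $D'$, the map $f$ has bounded distortion and $r(y)\le Cw$. Integrate and sum to obtain (4.4).

**Step 2: $Y\le CX$.** Write $r=r(y)$. If $r>L$, then $a(y,h)\le r$.

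Suppose $r_1\le r\le L$. Let $v$ be the singular value nearest to $y$. Take $k$ from Lemma 3 and put $s=e^{-r}|Df^k(v)|$. Lemma 1, (W3) and (4.2) give
$$\tilde T(z,e^{-h-r})\le Cr+\tilde T(z_k,ce^{-h}s)\qquad(z\in D_y).$$
The image under $f^k$ of normalized area on $D_y$ has density at most $Cs^{-2}$. It is supported in $B(v_k,Cr^\beta s)$, a ball of radius at least $\sigma(v_k)$.

Apply (4.4) to this ball, with $h+\beta\log r+C$ in place of $h$. By (W2) and $w(v_k)\le Kr^\gamma$,
$$a(y,h)\le Cr+CY(1+h)\,r^{2\beta+\gamma}\log r.$$
Since $2\beta+\gamma<1$, the last term is at most $\frac12Y(1+h)r$ once $r$ exceeds a constant $r_3\geq r_1$. For $r\le r_3$, (4.3) gives $a(y,h)\le CX(1+h)$. Hence $Y\le CX+Y/2$.

**Step 3: $X$ is bounded.** Otherwise there are $\lambda_j\to0$ satisfying $H(K,L_j)$, with $X_j\to\infty$. Let $\mu$ be a weak limit of the probability measures with densities $(\tilde\tau_j/X_j)^p$.

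Let $z$ be conical for $f_0$, and let $n$ be one of its conical times. Put $B_n=B(z,c/|Df_0^n(z)|)$. For large $j$, (4.2) gives
$$\tau_j\le W_n+T(f_{\lambda_j}^n(\cdot),c)\quad\text{on }B_n.$$
Here $W_n$ is bounded independently of $j$. By (4.3) and bounded distortion, $\mu(B_n)\le C|B_n|$, with $C$ independent of $z$ and $n$. These balls shrink to $z$. By Besicovitch's covering theorem, $\mu$ is absolutely continuous on the conical set.

Let $z$ be terminal, and let $k$ be least with $\sigma_0(z_k)=0$. For small $s$ and large $j$, the map $f_{\lambda_j}^k$ sends $B(z,s)$ with bounded distortion into $B(x_j,C_zs)$, where $x_j=\psi_{\lambda_j}(z_k)$. We have $\sigma_{\lambda_j}(x_j)=0$. By (4.2), (4.4) and Step 2,
$$\mu(B(z,s))\le C_z'\limsup_j\int_{B(x_j,C_z's)}w_{\lambda_j}^p.$$
This tends to zero with $s$, by uniform integrability. So the countable terminal set has no mass, and $\mu$ is absolutely continuous.

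But almost every point enters $B_\delta$ under $f_0$. Near such a point, $\tau_j$ is bounded for large $j$. Hence $\mu$ vanishes on an open set of full area, a contradiction.

**Step 4: the mean.** The map $f_0$ satisfies $H(K_0,L)$ for some $K_0$ and all $L$. Thus $\tau_0\in L^p$.

Every compact subset of $U_{\lambda=0}$ lies in $U_\lambda$ for small $\lambda$, because finite chains of regular branches persist. Therefore $\limsup_{\lambda\to0}\tau_\lambda\le C\tau_0$ pointwise, with $C$ independent of $K$. For fixed $K$, Step 3 makes the truncated costs uniformly integrable. The reverse Fatou lemma gives the second bound with $M=1+C\int\tau_0$, after decreasing $\varepsilon_K$. ∎

### 4.3 Two consequences

**Proposition 5.** *There is $K_1$, independent of $K$, with the following property. Let $|\lambda|<\varepsilon_K$ satisfy $H(K,L)$, and let $1\le\ell<L/K_1$. For all $z$ outside a set of area $C\ell^{1-p}$, there is a branch of some order $m$ on $B(z_m,R/2)$, sending $z_m$ to $z$, with*
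$$|Df^m(z)|\ge e^{2\ell},\qquad W_m(z)\le K_1\ell.$$

*Proof.* Let $Z_j$ be the supremum of $\tilde\tau$ on the cell containing $F^{j-1}z$. At the first step where there is no such cell put $Z_j=L$, and afterwards put $Z_j=0$.

Costs vary by a bounded factor on each cell. By (M) and Proposition 4, the conditional mean of $Z_j$ given the earlier cells is at most a constant $M'$ independent of $K$. Also $\mathbb EZ_j^p\le CX_K^p$.

For martingale differences $Y_j$ and $1<p\le2$, one has $\mathbb E|\sum Y_j|^p\le C\sum\mathbb E|Y_j|^p$ [BE]. Markov's inequality gives
$$\big|\{Z_1+\dots+Z_J>(M'+1)J\}\big|\le CJ^{1-p}.$$
Take $J=\lceil2\ell+C\rceil$, so that $|DF^J|\ge e^{2\ell}$. Choose $K_1$ so that $(M'+1)J\le K_1\ell$ for all $\ell\ge1$. Outside the exceptional set no $Z_j$ reaches $L$, and the inverse branch of $F^J$ has the required properties. ∎

**Proposition 6.** *If $|\lambda|<\varepsilon_K$ satisfies $H(K,L)$ for all $L$, then $f_\lambda$ has properties 1 and 3 of a stochastic map.*

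*Proof.* We have $\tau\in L^p$, so $F$ is defined almost everywhere. Almost every point lies in arbitrarily small sets $g(U)$, each containing a prepole. Hence $J(f)=\widehat{\mathbb C}$.

Write $F(z)=f^{n(z)}(z)$. The measure $\mu=\sum_{i\ge0}f^i_*(\nu|_{\{n>i\}})$ is invariant, ergodic and absolutely continuous, and
$$\int w\,d\mu=\int\tau\,d\nu<\infty.$$
So $\mu$ is finite and $\log|Df|$ is integrable, with integral $\int\log|DF|\,d\nu>0$. Finally, $\mu\ge f_*\nu$, and $f(U\setminus\{\infty\})$ omits at most two points by Picard's theorem. Thus $\mu$ is equivalent to area. ∎

## 5. Proof of Theorem A

First let the parameter be one-dimensional. Persistently preperiodic singular values satisfy the Collet–Eckmann condition and $H(K,L)$ for all $L$, if $K$ is large and $\lambda$ is small. So we consider only active ones.

We fix small constants $\eta\le R/8$ and $\theta$, then a large $K$, and then take $N$ large. Put
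$$L_0=N/2,\qquad \ell_j=L_j^\gamma,\qquad L_{j+1}=L_j+\ell_j.$$

A *chart of level $j$* for $v$ consists of an integer $n$ and a holomorphic map $\Lambda:B(x,\eta)\to\{|\lambda|<2e^{-N}\}$. We require $|D\Lambda(x)|\le e^{-L_j}$ and, for every $\lambda=\Lambda(y)$:

- **(C1)** $f_\lambda^n(v(\lambda))=y$.
- **(C2)** $|Df^n(v)|\ge e^{L_j}$, $\ W_n(v)\le\frac K2L_j$, and $w(v_i)\le\frac K2L_j^\gamma$ for $i<n$.
- **(C3)** $v$ satisfies $H(K,L_j)$, and $\log|Df^i(v)|\ge i/K-K$ for $i\le n$.

By (C1), $\Lambda$ is univalent. Its *core* is $\Lambda(B(x,\theta\eta))$. By Koebe, for small $\theta$ the core lies in a round disc $\Delta_\Lambda$ with $5\Delta_\Lambda\subset\Lambda(B(x,\eta/4))$.

By (2.3), local inverses of $\xi_v$ are charts of level $0$ whose cores cover $A_N$, provided $\eta$ is small and $K,N$ are large.

**Lemma 7.** *Suppose the core of a level $j$ chart $\Lambda$ contains a parameter $\lambda_*$ satisfying $H(K,L_j)$. Then, for all $z\in B(x,\eta/4)$ outside a set of area $C\ell_j^{1-p}$, the parameter $\Lambda(z)$ lies in the core of a level $j+1$ chart for $v$.*

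*Proof.* Write $L=L_j$ and $\ell=\ell_j$. Apply Proposition 5 to $f_{\lambda_*}$. For nonexceptional $z$ we get a branch $g$ of order $m$ on $B(y,4\eta)$, with $g(y)=z$. On $B(y,2\eta)$ its cost is at most $CK_1\ell$, and
$$e^{-C\ell}\le|Dg|\le Ce^{-2\ell}.$$

Let $\Delta=\{|\lambda-\lambda_*|<e^{-L/2}\}$. For $\lambda\in\Delta$, continue the branch one step at a time using (W3). Along an orbit $(z_i)$ of the branch, the displacements satisfy
$$e_m=0,\qquad e_i\le Ce^{w(z_i)}(e_{i+1}+|\lambda-\lambda_*|).$$
Hence $e_i\le e^{C\ell-L/2}\le e^{-L/3}$. This is much smaller than $d(z_i)\ge e^{-C\ell}$ for $1\le i\le m$, so each use of (W3) is justified.

We obtain inverses $g_\lambda$ of $f_\lambda^m$ on $B(y,2\eta)$, holomorphic in $\lambda\in\Delta$ and within $e^{-L/3}$ of $g$. Their costs are at most $K_2\ell$, where $K_2$ is independent of $K$. We require $K\ge2K_2$. Cauchy's estimates and Rouché's theorem give
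$$|Dg_\lambda|\le Ce^{-2\ell}\text{ on }B(y,\eta),\qquad g_\lambda(B(y,\eta))\subset B(x,\eta/2),\qquad z\in g_\lambda(B(y,\theta\eta)).\tag{5.1}$$

For $y'\in B(y,\eta)$, the map $\lambda\mapsto\Lambda(g_\lambda(y'))$ sends $\Delta$ into the disc of radius $Ce^{-L}$ about $\lambda_*$. It has a unique fixed point $\Lambda'(y')$, where its derivative is $O(e^{-L/2})$. Thus $\Lambda'$ is holomorphic, and
$$|D\Lambda'(y)|\le Ce^{-L-2\ell}\le e^{-L_{j+1}}.$$

We check that $\Lambda'$ is a chart with time $n+m$. Its image lies in that of $\Lambda$. The fixed point equation gives (C1), and the bounds on $g_\lambda$ give (C2). Since $L_{j+1}\le2L_j$, the time $n+m$ verifies $H(K,L_{j+1})$ for $r\in(L_j,L_{j+1}]$. For $n<i\le n+m$,
$$\log|Df^i(v)|\ge L-K_2\ell\ge L_{j+1}/2\ge i/K.$$
This gives (C3).

Finally let $\lambda=\Lambda(z)\in\Delta$. By (5.1), $z=g_\lambda(y')$ for some $y'\in B(y,\theta\eta)$. So $\lambda=\Lambda'(y')$ lies in the core of $\Lambda'$. ∎

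Let $\Gamma_j$ be the set of $\lambda\in A_N$ that lie in the core of a level $i$ chart for every active $v$ and every $i\le j$. Then $\Gamma_0=A_N$, and every parameter in $\Gamma_j$ satisfies $H(K,L_j)$.

Fix $v$, and consider the level $j$ charts whose cores meet $\Gamma_j$. By Vitali's lemma, choose disjoint discs $\Delta_\Lambda$ such that the discs $5\Delta_\Lambda$ cover $\Gamma_j$. By Lemma 7 and Koebe, the proportion of each $5\Delta_\Lambda$ not covered by level $j+1$ cores is at most $C\ell_j^{1-p}$. Summing over discs and singular values gives
$$|\Gamma_j\setminus\Gamma_{j+1}|\le C\ell_j^{1-p}|A_N|.$$
Since $\gamma p>1$,
$$\sum_j\ell_j^{1-p}=\sum_j(L_{j+1}-L_j)L_j^{-\gamma p}\le CN^{1-\gamma p}\longrightarrow0.$$
Parameters in $\bigcap_j\Gamma_j$ are stochastic, by (C3) and Proposition 6. This proves the theorem in dimension one.

If some $v$ is active, these parameters lie in the bifurcation locus. Indeed, each lies in arbitrarily small sets that the functions $\lambda\mapsto f_\lambda^n(v(\lambda))$ map onto balls of radius $\eta/2$.

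In higher dimension, let $\Sigma$ be the set of Collet–Eckmann parameters such that, for some integer $K$, we have $|\lambda|<\varepsilon_K$ and $H(K,L)$ for all $L$. This Borel set consists of stochastic parameters, by Proposition 6. We have shown that it has density one at $0$ in every complex line through $0$. Integrate over the lines and apply dominated convergence. ∎

## 6. Proof of Theorem B

All singular values are active on almost every complex line through $0$. By dominated convergence for (a), and Fatou's lemma for (b), we may assume that the parameter is one-dimensional.

Write $f=f_0$ and $\alpha=2/\rho\le1$. Fix $0<\varepsilon<1/10$. Constants are independent of $\varepsilon$, and $N$ is large depending on $\varepsilon$.

### 6.1 Estimates for the Misiurewicz map

Let $E_v(r)$ be the union of the logarithmic tracts over $B(v,e^{-r})$. For large $r$ it lies in $U$, and
$$|E_v(r)|=(b_v+o(1))\,r^{-\alpha},\tag{6.1}$$
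where $b_v>0$ exactly when $v$ is an asymptotic value. Indeed, by the classical asymptotics of Nevanlinna functions [N, H], each tract has the form
$$\operatorname{Re}\big(bz^\rho(1+o(1))\big)>r+O(1),\qquad b\neq0,$$
within a sector slightly wider than $\pi/\rho$. Rescale $z$ by $r^{1/\rho}$ and use dominated convergence.

Define the *holes*
$$\mathcal H=\bigcup_{v\in S_0}B\big(v,e^{-(1-3\varepsilon)k_vN}\big),$$
and let $\mathcal A=\bigcup_vE_v((1-3\varepsilon)k_vN)$ be the union of the tracts over them. For every $n\ge1$,
$$|\{x:\ x_n\in\mathcal H,\ x_{n-1}\notin\mathcal A\}|\le Ce^{-cN}.\tag{6.2}$$
To see this, pull back a fixed small disc about $v$. If the first pullback is not a tract, it is a disc mapped with bounded degree, branched at most over $v$. It contains no point of $P$, so all further pullbacks are univalent. By Koebe, the preimage of the hole occupies a proportion at most $Ce^{-cN}$ of each resulting disc. These discs are disjoint.

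Let $V$ be a union of small coordinate discs about the points of $P$. By (2.3), we may assume that $\xi_v(A_N)$ avoids $V\cup\widehat U$. Put
$$d_P=\min\{\tfrac14,\operatorname{dist}(\cdot,P)\},\qquad \chi=1_{\widehat{\mathbb C}\setminus V}\Big(1+\log^+\frac{|Df|}{d_P\circ f}\Big).$$
We have $|Df|/(d_P\circ f)\le C(1+|z|^2)\sum_{a\in P}|f'/(f-a)|$. The lemma on the logarithmic derivative therefore gives $\chi\in L^1$.

**Lemma 8.** *The sum $\hat\chi$ of $\chi$ along one step of $F$ is integrable on $U$.*

*Proof.* Cover $\widehat{\mathbb C}\setminus V$ by finitely many small balls $D$, all of whose pullbacks have bounded distortion and diameter less than $\delta/2$. In each $D$, choose a ball $D'$ with $f^kD'\subset\frac12B_\delta$ for some $k\ge1$.

Consider the branches $g$ on $D$, of any order $n$, along which some orbit avoids $U$ at times $1,\dots,n$. Points of $g(D')$ first enter $\frac12B_\delta$, at a positive time, between times $n+1$ and $n+k$. So the sets $g(D')$ overlap at most $k$ times. Hence $\sum_g|Dg|^2\le C$ on $D$. Changing variables gives $\int_U\hat\chi\le C\int\chi$. ∎

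By Birkhoff's theorem for $\nu$,
$$\Big|\Big\{x:\sum_{j=0}^{J}\hat\chi(F^jx)>CJ\Big\}\Big|\to0\quad\text{as }J\to\infty.\tag{6.3}$$

Suppose $x\notin V$ and $\sum_{i\le n}\chi(x_i)\le Q\le N$. We record two consequences.

**(i)** If $x_n\notin V$, then $|Df^n(x)|\le e^{CQ}$ and $\sigma(x_n)\ge e^{-Q}$.

The second bound is immediate. For the first, use a conformal metric comparable to the spherical metric divided by $d_P$, and equal to $|d\zeta_{a,0}|/|\zeta_{a,0}|$ near each $a\in P$. In this metric $f$ is a local isometry on $V\setminus P$, and the logarithm of its derivative is at most $C\chi$ elsewhere.

**(ii)** If $x_1,\dots,x_n\notin\mathcal H$, then $d_P(x_i)\ge e^{-CN}$ for $i\le n$, and $n\le CN^2$.

Indeed, there are at most $N$ times outside $V$. An entry into $V$ near $S_0$ has $d_P\ge e^{-CN}$, because it avoids $\mathcal H$. At any other entry $x_{i+1}$, (2.1) gives $|Df(x_i)|\ge c$, so $d_P(x_{i+1})\ge ce^{-Q}$. In either case, linearization shows that the orbit leaves $V$ within $CN$ steps, and that $d_P$ drops by at most a constant factor meanwhile.

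### 6.2 Good points produce attracting cycles

Call $x$ *good with target $v'$* if, for some $n\le CN^2$, the point $y=x_n$ satisfies
$$y\in E_{v'}((1+3\varepsilon)k_{v'}N),\qquad \sigma(y)\ge e^{-\varepsilon N/10},\qquad |Df^n(x)|\le e^{\varepsilon N/10},$$
while $x_1,\dots,x_n\notin\mathcal H$ and $d_P(x_i)\ge e^{-CN}$ for $0\le i\le n$.

Put $B_v=B(v(\lambda),e^{-(1+\varepsilon)k_vN})$.

**Lemma 9.** *If $\lambda\in A_N$ and $x=\xi_v(\lambda)$ is good with target $v'$, then an iterate of $f_\lambda$ maps $B_v$ into a compact subset of $B_{v'}$.*

*Proof.* Using cutoff functions, choose a holomorphic motion $h_t$ by uniformly bi-Lipschitz maps, equal to translation by $\hat a(t)-a$ near each $a\in P$, and to the identity on $\widehat U$.

Consider one step. Suppose $\operatorname{dist}(z,x_i)\le d_P(x_i)/2$, and similarly for $f(z)$ and $x_{i+1}$. For $|t|<e^{-(1-\varepsilon)N}$, the point $h_t(fz)$ avoids $S_t$. This is because $x_{i+1}\notin\mathcal H$ and $\operatorname{dist}(u(t),\hat u(t))\le C|t|^{k_u}$ for $u\in S_0$.

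So $z$ continues holomorphically to a solution $z(t)$ of $f_t(z(t))=h_t(fz)$ on this disc. The solution omits $h_t(P)$. Normalize the nearest point of $h_t(P)$, and two others, to $0,1,\infty$. The hyperbolic density of $\mathbb C\setminus\{0,1\}$ near $0$ is comparable to $1/(|\zeta|\log(1/|\zeta|))$. Since $d_P(x_i)\ge e^{-CN}$, the Schwarz lemma gives
$$\operatorname{dist}(h_\lambda^{-1}z(\lambda),z)\le CNe^{-\varepsilon N}d_P(z).\tag{6.4}$$

Let $g$ be the inverse branch of $f^n$ with $g(y)=x$, on a small fixed ball about $y$. By Koebe, its orbits stay within $d_P(x_i)/4$ of $x_i$. Perturb its steps successively, from last to first, using (6.4).

Inverse branches of iterates of $f$ are univalent on every ball $B(z,d_P(z))$, and their images omit $P$. By Koebe, they multiply small errors, measured relative to $d_P$, by at most a constant, whatever their order. Summing the $n$ errors gives a relative error at most $CN^3e^{-\varepsilon N}$ at every stage. This justifies each use of (6.4) inductively. We obtain an inverse branch $g_\lambda$ of $f_\lambda^n$ within $e^{-\varepsilon N/2}$ of $g$.

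By linearization near $P$ and Rouché's theorem,
$$f_\lambda^{n_v}(B_v)\subset B(x,Ce^{-\varepsilon N})\subset g_\lambda\big(B(y,e^{-\varepsilon N/5})\big).$$
The map $\psi_\lambda^{-1}$ sends $B(y,e^{-\varepsilon N/5})$ into $B(y,c_0\sigma(y))$. The map $f$ sends that ball into $B(v',2e^{-(1+3\varepsilon)k_{v'}N})$. The Hölder exponent of $\phi_\lambda$ tends to $1$, so
$$f_\lambda^{n_v+n+1}(B_v)\subset B\big(v'(\lambda),e^{-(1+2\varepsilon)k_{v'}N}\big).\qquad∎$$

### 6.3 Counting good points

Let $\mathcal A'_v$ be the union of the cells contained in $E_v((1+3\varepsilon)k_vN)$, and let $\mathcal A'=\bigcup_v\mathcal A'_v$. By Koebe, $d\circ f$ varies by a bounded factor on each cell. Thus (6.1) gives, for each asymptotic value $v$,
$$|\mathcal A'_v|\asymp N^{-\alpha},\qquad |\mathcal A\setminus\mathcal A'|\le C\varepsilon N^{-\alpha}.$$
The cells meeting $\mathcal A$ have total area at most $CN^{-\alpha}$.

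Let $J\to\infty$ with $J\le c\varepsilon N$, where $c$ is small. Consider the points $x\notin V\cup\widehat U$ whose $F$-orbit first visits $\mathcal A$ within $J$ steps, and does so in $\mathcal A'_{v'}$. *Outside a set of area $o(1)$, these points are good with target $v'$.*

Indeed, (6.3) and (i) give the bounds on $\sigma$ and $|Df^n|$. By (ii), the first entry into $\mathcal H$ occurs by time $CN^2$. By (6.2), outside a set of area $CN^2e^{-cN}$, that entry comes from $\mathcal A$. Since $F$ is the first entry map to $U\supset\mathcal A$, it comes from the visit under consideration. The remaining conditions follow from (ii).

**Proof of (a).** Fix a large $b$ and take $J=\lceil bN^\alpha\rceil$. Since $\alpha<1$, we have $J=o(N)$. By (M), the probability of missing $\mathcal A'$ for $J$ steps is at most $e^{-cb}$. The probability of visiting $\mathcal A\setminus\mathcal A'$ in that time is at most $Cb\varepsilon$.

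By (2.3), each $\xi_v$ pushes normalized area on $A_N$ to a measure of bounded density. So all the points $\xi_v(\lambda)$ are good, except for a proportion
$$C(e^{-cb}+b\varepsilon)+o(1)$$
of $A_N$. For the remaining parameters, Lemma 9 maps every $B_v$ compactly into some $B_{v'}$. The assignment $v\mapsto v'$ is eventually periodic. By the Schwarz lemma, every singular value is attracted to an attracting cycle. Let $N\to\infty$, then $\varepsilon\to0$, then $b\to\infty$.

**Proof of (b).** Now $\alpha=1$. Fix $\varepsilon$ and an asymptotic value $v$. Take $J=\lfloor bN\rfloor$ with $b>0$ small.

By (2.3), $\xi_v(A_N)$ contains a ball of definite radius. By compactness, it contains one of finitely many fixed cylinders $Z$ of $F$. Say $Z$ has depth $j_0$. For large $N$, the cells defining $Z$ do not meet $\mathcal A$.

For $j_0\le j\le J$, consider the event that $F^jx\in\mathcal A'_v$ and that no earlier cell of the orbit meets $\mathcal A$. By (M), its probability conditional on $Z$ is at least $(1-Cb)c/N$. These events are disjoint. Hence a definite area of $\xi_v(A_N)$ consists of good points with target $v$.

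By (2.3) and Lemma 9, for a definite proportion of $\lambda\in A_N$ an iterate maps $B_v$ compactly into itself. Then $v(\lambda)$ is attracted to an attracting cycle. ∎

## 7. Proofs of the corollaries

**Corollary D.** The function $G_m$ has Schwarzian derivative $2z^{m-2}$, so it belongs to $\mathcal N_m$ [N]. It satisfies $G_m(\omega z)=\omega G_m(z)$ for $\omega=e^{2\pi i/m}$. Its consecutive asymptotic values are therefore $a,\omega a,\dots$. Consecutive values are distinct, so $a\ne0,\infty$.

Thus $0$ is not a singular value, and $G_m$ has infinitely many zeros $z_n$. For $\lambda=z_n/a$ with $|\lambda|>1$, all asymptotic values of $\lambda G_m$ map to the repelling fixed point $0$. These parameters are Misiurewicz.

No preperiodic relation persists. Otherwise it would continue analytically, off a closed countable set, to small $\lambda\neq0$. There the asymptotic values converge to $0$ without landing on it. Finally, by symmetry, if one asymptotic value is attracted to an attracting cycle, then all are. Apply Theorems A and B with $\rho=m/2$. ∎

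**Corollary C.** In the tangent family, parameters at which an asymptotic value lands nonpersistently on a repelling cycle are dense in the bifurcation locus [ABF, Theorem E and Corollary 5.6]. They are Misiurewicz in our sense, because the two asymptotic values are symmetric and omitted. Theorem A applies at each of them. Section 5 shows that the stochastic parameters it constructs lie in the bifurcation locus.

For $m=2,3$, the class $\mathcal N_m$ consists of the maps $M\circ G_m\circ A$, with $M$ Möbius and $A$ affine. This is locally a natural family. It contains Misiurewicz maps by Corollary D, so Theorem A applies. ∎
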